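\documentclass{amsart}

\usepackage{hyperref}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\Kh}{\mathrm{Kh}}

\begin{document}

\title[Knot surgery and the colored Jones polynomials]{Knot surgery $4$-manifolds and the colored Jones polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_K$ be the result of knot surgery on a fishtail neighborhood $N$. It is homeomorphic to $N$ for every knot $K$. We show that its diffeomorphism type determines all colored Jones polynomials of $K$, and its Khovanov homology up to a grading shift, modulo taking the mirror image. In particular, knots with the same Alexander polynomial and the same knot Floer homology give an infinite family of homeomorphic, mutually nondiffeomorphic symplectic $4$-manifolds with boundary. The proof uses skein lasagna modules in an infinite cyclic covering, and no gauge theory.
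\end{abstract}

\maketitle

\section{Introduction}

A basic problem of $4$-manifold topology is to understand what the Seiberg-Witten invariants fail to see, and the standard test case is knot surgery. Fintushel and Stern~\cite{FS:98} proved that the Seiberg-Witten invariant of a knot surgery $4$-manifold $X_K$ records the Alexander polynomial of $K$ and nothing else about $K$. They conjectured that, for a K3 surface $X$, the manifold $X_K$ nevertheless remembers the knot~\cite{FS:ICM}; see also~\cite{Donaldson}. A knot and its mirror image give the same manifold, so these two have to be identified.

Little is known in this direction. Fintushel and Stern~\cite{FS:99} modified the construction so that a $2$-bridge knot $b(p,q)$ gives a closed manifold with fundamental group $\Z_p$, and they separated one pair of such manifolds by the Seiberg-Witten invariants of the universal coverings. Park and Yun~\cite{PY} obtained arbitrarily large finite families in this way. The knot invariant detected there is again an Alexander polynomial, that of a covering link. Levine, Lidman and Piccirillo~\cite{LLP} used Heegaard Floer homology to show that surgery with a knot of Alexander polynomial one can change a smooth structure.

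In this article we show that knot surgery remembers invariants of a different kind. We work in the neighborhood $N$ of a fishtail fiber, which is contained in every cusp neighborhood, and we match the meridian of $K$ with the vanishing cycle. The resulting manifolds $N_K$ are local models for the $X_K$: a diffeomorphism $N_K \to N_{K'}$ which is the identity on the boundary gives a diffeomorphism $X_K \to X_{K'}$ for every $X$ containing $N$. So the conjecture predicts that $N_K$ depends on much more than the Alexander polynomial. We write $K^*$ for the mirror image of $K$, and $J_n(K)$ for the Jones polynomial of $K$ colored by the $(n+1)$-dimensional representation of $\mathfrak{sl}_2$.

\begin{thm}\label{Main Theorem}
For every knot $K$, the manifold $N_K$ is homeomorphic to $N$ relative to the boundary. Suppose that $N_K \,\sharp\, k\CPb$ and $N_{K'} \,\sharp\, k\CPb$ are diffeomorphic for some $k \ge 0$. Then, after possibly replacing $K'$ by its mirror image,
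\[
J_n(K) = J_n(K') \quad \text{for all } n \ge 1 .
\]
Moreover, the rational Khovanov homologies of $K$ and $K'$, and all their colored Khovanov homologies, are isomorphic up to shifts of the bigrading.
\end{thm}

No condition is imposed on the restriction of the diffeomorphism to the boundary. To our knowledge, this is the first result which recovers a quantum invariant of $K$ from the smooth structure produced by knot surgery. It applies to knots which agree in the Floer theoretic invariant behind the Alexander polynomial, and to the pairs of knots from~\cite{FS:99} and~\cite{PY}.

\begin{cor}\label{Main Corollary}
\begin{itemize}
\item[(a)] There are fibered knots $K_0, K_1, K_2, \dots$ with isomorphic knot Floer homology such that the symplectic $4$-manifolds $N_{K_i}$ are homeomorphic but mutually nondiffeomorphic.
\item[(b)] For each odd $p \ge 3$, the two fibered $2$-bridge knots $b(4p^3-p,\, 4p^2-1\pm 2p)$, which have the same Alexander polynomial, give nondiffeomorphic manifolds $N_K$.
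\end{itemize}
\end{cor}

These results do not settle the conjecture. The manifold $N_K$ has boundary and has fundamental group $\Z$, and the proof uses both facts. Whether two closed simply connected manifolds $X_K$ and $X_{K'}$ with the same nonzero Seiberg-Witten invariant can be nondiffeomorphic remains open.

To prove Theorem~\ref{Main Theorem}, we first identify $N_K$ with the exterior of the torus $S^1\times K$ after a blow-up at one of its points. In the infinite cyclic covering this torus becomes a cylinder with cross section $K$, and a diffeomorphism provides a second family of cross sections, of type $K'$. Comparing cross sections of a periodic manifold is a familiar idea in Floer theory~\cite{Froyshov, Gadgil}. We apply it to the skein lasagna modules of Morrison, Walker and Wedrich~\cite{MWW}, which Ren and Willis~\cite{RW} first used to detect exotic $4$-manifolds. Each blow-up adds a full twist to the cables of the cylinder. By a nonvanishing theorem of~\cite{RW}, the leading term of the induced map is the one which defines Rozansky's colored Khovanov homology~\cite{Rozansky}. The main difficulty is that the region between a $K$-section and a $K'$-section is not known to be standard, so it induces only a map with coefficients in an unknown vector space. We show that four consecutive regions force this map to be a pure tensor, and this yields the isomorphism.

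\section{Preliminaries}

\subsection{Knot surgery on a fishtail neighborhood}

A fishtail neighborhood $N$ is obtained from $T^2\times D^2$ by attaching a $2$-handle along an essential simple closed curve of $T^2\times\{\mathrm{pt}\}\subset T^2\times\partial D^2$, with framing $-1$ relative to the product framing. This curve is the vanishing cycle. Let $E_K$ be the exterior of a knot $K\subset S^3$, with meridian $m$. Knot surgery replaces $T^2\times D^2$ by $S^1\times E_K$, so that $S^1 \times m$ goes to $T^2$ and the longitude goes to $\partial D^2$.

\begin{defn}
The manifold $N_K$ is obtained from $S^1\times E_K$ by attaching a $2$-handle along $\{\mathrm{pt}\}\times m$ with framing $-1$.
\end{defn}

Thus $N_K=N$ for the unknot, and $\partial N_K=\partial N$ for every $K$. Since $m$ normally generates the knot group, $\pi_1(N_K)=\Z$ is generated by the $S^1$ factor. If $K$ is fibered, then $N_K$ is symplectic, because it is a codimension zero submanifold of the symplectic manifold $E(2)_K$~\cite{FS:98}.

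\subsection{Skein lasagna modules}\label{Section:lasagna}

All vector spaces are over $\Q$. Tensor products are graded and follow the usual sign rule, which will play no role. For an oriented link $L$ in an oriented $3$-sphere, let $H(L)$ be its $\mathfrak{gl}_2$ link homology~\cite{MWW}. We grade it by pairs $(h,q)$ so that $H(L)\cong\Kh(L^*;\Q)$ in Khovanov's conventions. A cobordism $C$ then has bidegree $(0,\chi(C))$.

Let $W$ be a compact oriented $4$-manifold and let $L\subset\partial W$ be an oriented link. A \emph{filling} of $(W,L)$ consists of disjoint input balls in the interior of $W$, an oriented surface $C$ in their complement whose boundary consists of $L$ and of links $L_i$ in the boundaries of the balls, and labels in the spaces $H(L_i)$. The \emph{skein lasagna module} $\Sk(W;L)$ is spanned by the fillings, subject to multilinearity, isotopy and the following relation: the part of a filling inside a larger ball may be evaluated in link homology and replaced by a single input ball. The bidegree of a filling is $(0,\chi(C))$ plus the bidegrees of its labels. We write $\Sk(W)$ when $L$ is empty.

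Links and surfaces are framed in~\cite{MWW}. For $\mathfrak{gl}_2$, a framing only shifts the $q$-grading, and the framing of a surface can be altered by inserting input balls which contain framed unknots. So we suppress these framings.

\begin{thm}[\cite{MWW}, \cite{MN}]\label{Thm:sum}
\begin{itemize}
\item[(a)] $\Sk(B^4;L)=H(L)$.
\item[(b)] Removing a $4$-ball from the interior of $W$ does not change $\Sk(W;L)$.
\item[(c)] If $W$ is a connected sum or a boundary connected sum of $W_1$ and $W_2$, then the union of fillings induces an isomorphism
\[
\Sk(W_1;L_1)\otimes\Sk(W_2;L_2)\cong\Sk(W;L_1\sqcup L_2).
\]
\end{itemize}
\end{thm}

Let $R$ be a connected oriented cobordism from a $3$-sphere $S_0$ to a $3$-sphere $S_1$, and let $L_i\subset S_i$ be a link contained in a fixed $3$-ball $B_i$. We write $-L_0$ for $L_0$ regarded as a part of the boundary of a cobordism which starts at $L_0$. The cylinder on $L_0$ gives a perfect pairing between $H(L_0)$ and $H(-L_0)$. A collar of $B_i$ is a boundary connected summand of $R$, so Theorem~\ref{Thm:sum} gives
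\begin{equation}\label{Eqn:hom}
\Sk(R;-L_0\sqcup L_1)\cong\Sk(R)\otimes H(-L_0)\otimes H(L_1)\cong\Sk(R)\otimes\mathrm{Hom}(H(L_0),H(L_1)).
\end{equation}
Therefore a filling $C$ defines a linear map
\[
F_C : H(L_0)\to\Sk(R)\otimes H(L_1),
\]
which is homogeneous if the labels of $C$ are.

\begin{lem}\label{Lemma:gluing}
Suppose that $(R,C)$ ends where $(R',C')$ starts. Then the union of fillings gives $\Sk(R\cup R')\cong\Sk(R)\otimes\Sk(R')$, and $F_{C\cup C'}=(1\otimes F_{C'})\circ F_C$.
\end{lem}

\begin{proof}
The first claim follows from Theorem~\ref{Thm:sum}(b) and (c). By (\ref{Eqn:hom}), it suffices to check the second when $C$ is the union of a filling of $(R,\emptyset)$ and two input balls, each joined to the boundary by a cylinder in a collar of $B_i$, and $C'$ has the same form. After the gluing, the two middle input balls and the cylinder between them lie in a $4$-ball $B_1\times[-1,1]$. This ball evaluates to the pairing of the two labels, which is composition in (\ref{Eqn:hom}).
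\end{proof}

Let $T_n$ be the positive $(n,n)$ torus link, which is the link of $n$ complex lines through the origin of $\mathbb{C}^2$. For $n\ge1$, the homology $H(T_n^*)=\Kh(T_n;\Q)$ is supported in degrees $h\ge0$. Its $h=0$ part has dimension two and lies in the degrees $q=n^2-2n$ and $q=n^2-2n+2$. Let $v^*$ be a generator in bidegree $(0,n^2-2n)$. For $n=0$ we put $v^*=1\in\Q$.

Write $\CPb$ as the union of a $0$-handle, a $2$-handle attached along a $(-1)$-framed unknot, and a $4$-handle. The boundary of $n$ parallel cores of the $2$-handle is $T_n^*$. Let $x_n\in\Sk(\CPb)$ be the filling given by these cores, with the $0$-handle as an input ball labeled by $v^*$.

\begin{thm}[Ren and Willis \cite{RW}]\label{Thm:RW}
For every $n\ge0$, the class $x_n$ is nonzero.
\end{thm}

\begin{proof}
This is a form of their computation $s(\CPb;n)=|n|$ of the lasagna $s$-invariant, which rests on~\cite{Ren}. We explain the translation. Let $L_r$ be the cable of the $(-1)$-framed unknot with $n+r$ strands oriented one way and $r$ strands oriented the other way, so that $L_0=T_n^*$. Starting from the $2$-handle formula of~\cite{MN}, Ren and Willis describe the part of $\Sk(\CPb)$ in the homology class $n$ as a direct limit over $r$ of the symmetric parts of $H(L_r)$. The same description holds for the filtered module built from Lee homology. In both cases the connecting maps are symmetrized dotted annuli. So the Lee maps are filtered, and their leading terms are the Khovanov maps.

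The canonical Lee generator of $L_0$ is represented by a cycle whose leading term represents $v^*$, up to a nonzero scalar. By definition, $s(\CPb;n)$ is the filtration degree of its image in the limit. A filling of degree $q$ in our grading has degree $n^2-q$ in theirs. Hence $s(\CPb;n)=n$ says that this filtration degree is $n^2-n$ in our grading, which is the degree of $x_n$. If $x_n$ were zero, then the image of $v^*$ would vanish at some stage $r$. The image of the Lee generator would then have a representative in strictly higher filtration, which is a contradiction.
\end{proof}

\subsection{Colored Khovanov homology}\label{Section:colored}

Fix $n\ge1$. Let $v\in H(T_n)$ be the element dual to $v^*$, and extend it to a homogeneous basis $\mathcal{B}$ of $H(T_n)$. By duality,
\begin{equation}\label{Eqn:extremal}
\deg w<\deg v\quad\text{for all } w\in\mathcal{B}\setminus\{v\}
\end{equation}
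in the lexicographic order on pairs $(h,q)$.

Let $K_{n,f}$ be the link of $n$ parallel copies of an oriented knot $K$ with framing $f$. Up to a grading shift, $H(T_n)$ is the space of morphisms from the complex of the trivial $n$-braid to the complex of the full twist. So each $w\in H(T_n)$ induces a map
\[
\varphi_w : H(K_{n,f})\to H(K_{n,f+1}).
\]
The element $v$ corresponds to the inclusion of the oriented resolution, up to a nonzero scalar. We shift the gradings so that the maps $\varphi_v$ have degree zero, and we define the \emph{$n$-colored Khovanov homology} of $K$ by
\[
M_n(K)=\varinjlim_{f}\,\big(H(K_{n,f}),\varphi_v\big).
\]
We regard its bigrading as defined up to an overall shift. Note that $M_1(K)=H(K)$.

\begin{thm}[Rozansky \cite{Rozansky}, see also \cite{CK}]\label{Thm:Rozansky}
The homological degrees of $M_n(K)$ are bounded above, and $M_n(K)$ is finite dimensional in each homological degree and in each $q$-degree. Its graded Euler characteristic is
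\[
\pm q^{a}\,\frac{q^{n+1}-q^{-n-1}}{q-q^{-1}}\,J_n(K^*)
\]
for some integer $a$. Here $J_n$ is taken with the zero framing and equals $1$ on the unknot.
\end{thm}

\section{Main Construction}

\subsection{A torus in a closed $4$-manifold}

Let us blow up $S^1\times S^3$ at one point of $S^1\times K$ and at $k$ points away from it. The result is
\[
Z=(S^1\times S^3)\,\sharp\,(k+1)\CPb .
\]
Let $\Theta_K\subset Z$ be the proper transform of $S^1\times K$, which is a torus of self-intersection $-1$. The pair $(Z,\Theta_K)$ does not depend on an orientation of the torus, because complex conjugation of $\mathbb{C}^2$ lifts to the blow-up.

\begin{lem}\label{Lemma:exterior}
The exterior of $\Theta_K$ is $N_K\,\sharp\,k\CPb$. Every diffeomorphism between $N_K\,\sharp\,k\CPb$ and $N_{K'}\,\sharp\,k\CPb$ extends, after an isotopy, to an orientation preserving diffeomorphism $(Z,\Theta_K)\to(Z,\Theta_{K'})$.
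\end{lem}

\begin{proof}
The first exceptional sphere meets $\Theta_K$ once. The part of its tubular neighborhood which lies outside a neighborhood of $\Theta_K$ is a $2$-handle, attached to $S^1\times E_K$ along a meridian of $K$. The core of this handle and a normal disk of $\Theta_K$ form the exceptional sphere, so the framing is $-1$. This proves the first claim.

Hence $\partial N_K$ is the boundary of the disk bundle of Euler number $-1$ over a torus. Its fundamental group is the Heisenberg group, whose center is generated by the circle fiber. An automorphism of this group acts on the quotient $\Z^2$ by some $A\in GL(2,\Z)$ and on the center by $\det A$. It is induced by an $O(2)$-bundle automorphism covering $A$, composed with the fiberwise rotation given by a map $T^2\to S^1$. Such a map extends to an orientation preserving diffeomorphism of the disk bundle which preserves the zero section. Since $\partial N_K$ is Haken, homotopic diffeomorphisms of it are isotopic~\cite{Waldhausen}. This proves the second claim.
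\end{proof}

\begin{lem}\label{Lemma:homeo}
The identity of $\partial N_K=\partial N$ extends to a homeomorphism $N_K\to N$.
\end{lem}

\begin{proof}
Put $\Lambda=\Z[t^{\pm1}]$. We use the following theorem of Conway and Powell~\cite{CP}. Let $W_0$ and $W_1$ be compact oriented smooth $4$-manifolds with fundamental group $\Z$ and with the same connected boundary $Y$. Assume that the two inclusions induce the same surjection $\pi_1(Y)\to\Z$ and that $H_1(Y;\Lambda)$ is a torsion module. If an isometry of the $\Lambda$-valued intersection forms induces the identity on $H_1(Y;\Lambda)$, then the identity of $Y$ extends to a homeomorphism $W_0\to W_1$.

In our case $\pi_1(\partial N)\to\Z$ is onto. The corresponding covering of $\partial N$ is a circle bundle over a cylinder, so $H_1(\partial N;\Lambda)\cong\Z^2$ is torsion over $\Lambda$. Choose a map from $E_K$ to the solid torus which is the identity on the boundary and is an integral homology equivalence. Take its product with $S^1$, and extend it by the identity over the $2$-handle. We get a degree one map $N_K\to N$ which is the identity on the boundary. The infinite cyclic covering of $N_K$ is $\R\times E_K$ with $2$-handles attached, so this map is an isomorphism on homology with $\Lambda$ coefficients, by the Mayer-Vietoris sequence. It therefore induces an isometry of the intersection forms. By naturality of the exact sequence of the pair, this isometry induces the identity on $H_1(\partial N;\Lambda)$.
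\end{proof}

\subsection{Cables of an annulus}

We fix $n\ge1$ from now on. Let $R$ be a cobordism between $3$-spheres as in Section~\ref{Section:lasagna}, and let $C\subset R$ be an oriented annulus from a knot $K$ to a knot $K'$. For a normal vector field $\sigma$ on $C$, let $C^\sigma$ be the union of the push-offs of $C$ along $n$ distinct small positive multiples of $\sigma$.

There is an integer $e$ such that, for every $f$, the framings $f$ of $K$ and $f+e$ of $K'$ extend to a nowhere zero field $\sigma$. We choose one such field for each $f$. The surfaces $C^\sigma$ give homogeneous maps
\[
F^f : H(K_{n,f})\to\Sk(R)\otimes H(K'_{n,f+e}).
\]

Now let $\ell\ge1$. The framings $f$ and $f+e+\ell$ extend to a field $\sigma$ with exactly $\ell$ zeros, near each of which $\sigma$ has the form $\zeta=z$ for oriented complex coordinates $z$ on $C$ and $\zeta$ on the normal plane. Near a zero, $C^\sigma$ consists of $n$ complex lines. Given $w_1,\dots,w_\ell\in H(T_n)$, we replace a ball around the $i$-th zero by an input ball labeled by $w_i$. We denote this filling by $C^f(w_1,\dots,w_\ell)$. If $(R,C)$ is a product, then $C^f(w)$ induces the map $\varphi_w$ of Section~\ref{Section:colored}.

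\begin{lem}\label{Lemma:slide}
The class of $C^f(w_1,\dots,w_\ell)$ does not depend on the choice of $\sigma$ or of the coordinates. Consequently,
\[
F^{f+1}\circ\varphi_w=(1\otimes\varphi_w)\circ F^f
\quad\text{and}\quad
\varphi_w\circ\varphi_v=\varphi_v\circ\varphi_w .
\]
\end{lem}

\begin{proof}
After an isotopy, two choices have the same labeled zeros and agree near them. Let $P$ be the complement in $C$ of small disks around the zeros. Up to homotopy, the two fields differ by an element of $H^1(P,\partial P;\Z)$. This group is generated by the full rotations of the field in collars of the boundary circles of $P$, and one of these generators is redundant.

A rotation along the circle around a zero is realized by turning $\sigma$ and the coordinate $\zeta$ once around near that zero. Dragging a zero once around the core of $C$ changes the field by a rotation along a component of $\partial C$, up to sign and up to rotations of the first kind. This is because the winding numbers of $\sigma$ on the two sides of the path of the zero differ by one. Both moves are isotopies of the filling which return each input ball to its original parametrization. This proves the first claim.

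We may place the zero of $C^f(w)$ in a collar of either end of $C$, and this gives the first identity by Lemma~\ref{Lemma:gluing}. The second follows by placing two zeros in a product cobordism in either order.
\end{proof}

By Lemma~\ref{Lemma:slide}, each $\varphi_w$ induces a homogeneous operator $m_w$ on $M_n(K)$, of bidegree $\deg w-\deg v$, and $m_v$ is the identity. The maps $F^f$ induce a homogeneous map
\[
F_{(R,C)} : M_n(K)\to\Sk(R)\otimes M_n(K')
\]
which commutes with all $m_w$. These maps compose as in Lemma~\ref{Lemma:gluing}.

\begin{defn}
Let $M^{(j)}\subset M_n(K)$ be the sum of the images of all products of $j$ operators $m_w$ with $w\in\mathcal{B}\setminus\{v\}$. We put $M^{(0)}=M_n(K)$ and
\[
G_n(K)=\bigoplus_{j\ge0}M^{(j)}/M^{(j+1)} .
\]
\end{defn}

The map $F_{(R,C)}$ respects these filtrations, so it induces a homogeneous map
\[
\overline{F}_{(R,C)} : G_n(K)\to\Sk(R)\otimes G_n(K').
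\]

\begin{lem}\label{Lemma:graded}
The spaces $G_n(K)$ and $M_n(K)$ have the same dimension in each bidegree.
\end{lem}

\begin{proof}
Fix a homological degree $h$. It suffices to show that $M^{(j)}$ vanishes in degree $h$ for large $j$. By (\ref{Eqn:extremal}), each of the finitely many operators $m_w$ with $w\ne v$ either lowers the homological degree, or preserves it and lowers the $q$-degree. By Theorem~\ref{Thm:Rozansky}, the part of $M_n(K)$ in homological degrees $\ge h$ is finite dimensional. So a product which has a nonzero value in degree $h$ contains a bounded number of factors of the first kind. Comparing $q$-degrees, it also contains a bounded number of factors of the second kind.
\end{proof}

A \emph{standard block for $K$} is a pair $(R,C)$ obtained from $([0,1]\times S^3,[0,1]\times K)$ by blowing up $\ell\ge1$ interior points of the annulus, taking the proper transform, and blowing up any number of interior points away from the annulus.

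\begin{lem}\label{Lemma:block}
For a standard block there is a nonzero homogeneous element $z\in\Sk(R)$ such that $\overline{F}_{(R,C)}(\xi)=z\otimes\xi$ for all $\xi\in G_n(K)$.
\end{lem}

\begin{proof}
Let $D$ be a tubular neighborhood of one of the $\ell$ exceptional spheres which meet $C$. We may assume that $C^\sigma\cap D$ consists of $n$ fibers of this disk bundle. Their boundary is $T_n$. By Theorem~\ref{Thm:sum}, their class in $\Sk(D;T_n)\cong\Sk(\CPb)\otimes H(T_n)$ has the form
\[
\sum_{w\in\mathcal{B}}y_w\otimes w .
\]
Let us close up $D$ with an input ball labeled by $v^*$. On one hand we get $y_v$, since $v^*$ pairs to $1$ with $v$ and to $0$ with the other elements of $\mathcal{B}$. On the other hand, the fibers are parallel cores of the $2$-handle of $\CPb$, so we get $x_n$. Hence $y_v=x_n$.

After we blow down the $\ell$ spheres, $\sigma$ becomes a field on $[0,1]\times K$ with $\ell$ zeros of the form $\zeta=z$. We substitute the above sum for each of the $\ell$ copies of $D$ and apply Lemma~\ref{Lemma:slide}. Each blow-up away from $C$ contributes the empty filling $x_0$. If there are $r$ such blow-ups, we get
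\[
F_{(R,C)}=\sum_{w_1,\dots,w_\ell\in\mathcal{B}}\pm\,\big(x_0^{\otimes r}\otimes y_{w_1}\otimes\cdots\otimes y_{w_\ell}\big)\otimes m_{w_\ell}\cdots m_{w_1}.
\]
Every term in which some $w_i$ differs from $v$ raises the filtration, so it vanishes on $G_n(K)$. The remaining term is $z\otimes\mathrm{id}$ with $z=x_0^{\otimes r}\otimes x_n^{\otimes\ell}$. This element is nonzero by Theorems~\ref{Thm:sum} and~\ref{Thm:RW}.
\end{proof}

\subsection{A comparison of cross sections}

The next lemma removes the unknown coefficient spaces $\Sk(R)$. Two maps would not be enough for this, since any vector space is a retract of a tensor multiple of any nonzero one.

\begin{lem}\label{Lemma:pure}
Let $G_0=G_2=G_4$ and $G_1=G_3$ be nonzero bigraded vector spaces, let $A_1,\dots,A_4$ be bigraded vector spaces, and let $F_i:G_{i-1}\to A_i\otimes G_i$ be homogeneous linear maps for $1\le i\le4$. Suppose that, for $i=1,2,3$, there is a nonzero homogeneous element $z_i\in A_i\otimes A_{i+1}$ with
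\begin{equation}\label{Eqn:pure}
(1\otimes F_{i+1})F_i(\xi)=z_i\otimes\xi\quad\text{for all }\xi\in G_{i-1}.
\end{equation}
Then $G_0$ and $G_1$ are isomorphic up to a shift of the bigrading.
\end{lem}

\begin{proof}
Let $\xi\in G_0$ and write $F_1(\xi)=\sum_j a_j\otimes\eta_j$. We compute the composite of $F_1$, $F_2$ and $F_3$ in two ways, using (\ref{Eqn:pure}) for $i=1$ and for $i=2$. This gives
\[
z_1\otimes F_3(\xi)=\sum_j a_j\otimes z_2\otimes\eta_j
\quad\text{in } A_1\otimes A_2\otimes A_3\otimes G_1 .
\]
Choose homogeneous linear forms $\lambda$ on $A_2$ and $\mu$ on $A_3$ with $(\lambda\otimes\mu)(z_2)=1$, and apply them to the second and third factors. We obtain
\[
F_1(\xi)=a\otimes u(\xi),\quad\text{where } a=(1\otimes\lambda)(z_1)\ \text{ and }\ u=(\mu\otimes1)\circ F_3 .
\]
The element $a$ does not depend on $\xi$. The same argument for $F_2$, $F_3$ and $F_4$ gives $F_2(\eta)=b\otimes u'(\eta)$ for some $b\in A_2$ and some homogeneous map $u':G_1\to G_0$.

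Now (\ref{Eqn:pure}) for $i=1$ reads $a\otimes b\otimes u'u(\xi)=z_1\otimes\xi$. So $u'u$ is a nonzero multiple of the identity, and $u'$ is surjective. By (\ref{Eqn:pure}) for $i=2$, the map $F_2$ is injective, and hence so is $u'$. Therefore $u'$ is a homogeneous isomorphism.
\end{proof}

\begin{thm}\label{Thm:tori}
Suppose that there is an orientation preserving diffeomorphism $\psi:(Z,\Theta_K)\to(Z,\Theta_{K'})$. Then, after possibly replacing $K'$ by its mirror image, $M_n(K)$ and $M_n(K')$ are isomorphic up to a shift of the bigrading, and $J_n(K)=J_n(K')$, for all $n\ge1$.
\end{thm}

\begin{proof}
The product of reflections of $S^1$ and $S^3$ preserves the orientation of $S^1\times S^3$. It induces a diffeomorphism from $(Z,\Theta_{K'})$ to the corresponding pair for the mirror image of $K'$, and it acts by $-1$ on $\pi_1(Z)=\Z$. So we may assume that $\psi$ acts trivially on $\pi_1(Z)$. This choice is independent of $n$.

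Let $\widehat{Z}$ be the universal covering of $Z$. It is obtained from $\R\times S^3$ by periodic blow-ups, and the preimages of $\Theta_K$ and $\Theta_{K'}$ are cylinders $\widehat\Theta_K$ and $\widehat\Theta_{K'}$. A lift $\widehat\psi$ of $\psi$ carries the first cylinder to the second. It commutes with the deck transformations, so it preserves each end of $\widehat{Z}$. We orient the cylinders so that $\widehat\psi$ respects their orientations, and we orient $K$ and $K'$ accordingly. Reversing a knot does not change $M_n$ or $J_n$.

For each of the two pairs, choose a sphere $\{\mathrm{pt}\}\times S^3$ which misses the blow-up points. Its lifts meet the corresponding cylinder in copies of the corresponding knot. Let us call the lifts for $K$ the $K$-sections, and the preimages under $\widehat\psi$ of the lifts for $K'$ the $K'$-sections. Every section is compact and separates the two ends of $\widehat{Z}$, and there are sections of both kinds arbitrarily far out in the positive end. So we can choose disjoint sections $\Sigma_0,\dots,\Sigma_4$, ordered from the negative end to the positive end, such that $\Sigma_i$ is a $K$-section for even $i$ and a $K'$-section for odd $i$. Since $\widehat\psi$ preserves the orientation and the ends, the oriented pair $(\Sigma_i,\Sigma_i\cap\widehat\Theta_K)$ is identified with $(S^3,K)$ for even $i$ and with $(S^3,K')$ for odd $i$.

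Let $R_i$ be the region between $\Sigma_{i-1}$ and $\Sigma_i$, and let $C_i=R_i\cap\widehat\Theta_K$. Each $C_i$ is an annulus, because it lies between two disjoint essential circles of a cylinder. We do not know the diffeomorphism type of $(R_i,C_i)$. However, the union $(R_i\cup R_{i+1},C_i\cup C_{i+1})$ lies between two sections of the same kind. So it is a standard block for $K$ if $i=1,3$, and $\widehat\psi$ identifies it with a standard block for $K'$ if $i=2$.

We put $G_0=G_n(K)$, $G_1=G_n(K')$, $A_i=\Sk(R_i)$ and $F_i=\overline{F}_{(R_i,C_i)}$. The spaces $G_0$ and $G_1$ are nonzero by Theorem~\ref{Thm:Rozansky} and Lemma~\ref{Lemma:graded}. Lemmas~\ref{Lemma:gluing} and~\ref{Lemma:block} give (\ref{Eqn:pure}). Hence, by Lemmas~\ref{Lemma:pure} and~\ref{Lemma:graded}, the spaces $M_n(K)$ and $M_n(K')$ are isomorphic up to a shift.

Taking Euler characteristics, we get $J_n(K)=\pm q^{c}J_n(K')$ for some integer $c$. For every knot, $J_n$ has value $1$ and derivative $0$ at $q=1$. So the sign is positive and $c=0$.
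\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main Theorem}]
The first statement is Lemma~\ref{Lemma:homeo}. The others follow from Lemma~\ref{Lemma:exterior} and Theorem~\ref{Thm:tori}, since $M_1(K)\cong\Kh(K^*;\Q)$.
\end{proof}

\begin{rem}
By Lemmas~\ref{Lemma:exterior} and~\ref{Lemma:homeo}, all the tori $\Theta_K$ in the closed manifold $(S^1\times S^3)\,\sharp\,\CPb$ are equivalent under homeomorphisms. Theorem~\ref{Thm:tori} says that the smooth type of $\Theta_K$ determines the colored Jones polynomials of $K$ up to mirror image.
\end{rem}

\subsection{Knots with the same Alexander polynomial}

Finally we apply Theorem~\ref{Main Theorem} to two families of fibered knots.

\begin{proof}[Proof of Corollary~\ref{Main Corollary}(a)]
Let $K_0$ be the square knot, presented as a band sum of a two-component unlink. Let $K_i$ be obtained from it by adding $i$ full twists to the band. Hedden and Watson~\cite{HW} proved that all $K_i$ have isomorphic bigraded knot Floer homology. In particular they have the same Alexander polynomial, and they are fibered because $K_0$ is~\cite{Ni}. So the manifolds $N_{K_i}$ are symplectic, and they are homeomorphic by Lemma~\ref{Lemma:homeo}.

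Let $V_i(t)$ be the Jones polynomial of $K_i$. The oriented resolution of a crossing of the twisted band gives the unlink. So, for a suitable direction of twisting, the skein relation gives
\[
V_i(t)-1=t^{2i}\,\big(V_0(t)-1\big).
\]
The polynomial $V_0-1$ is nonzero and is invariant under $t\mapsto t^{-1}$. Hence the average of the highest and lowest degrees of $V_i-1$ is $2i$. For distinct $i,j\ge0$, it follows that $V_i(t)$ differs from both $V_j(t)$ and $V_j(t^{-1})$. By Theorem~\ref{Main Theorem}, the manifolds $N_{K_i}$ and $N_{K_j}$ are not diffeomorphic.
\end{proof}

For the second family we need all the colors. For an alternating knot, the coefficients at each end of $J_n$ stabilize, up to an overall sign, as $n\to\infty$. The two limits are power series called the head and the tail, and they are exchanged by taking the mirror image. We use the following facts from Armond and Dasbach~\cite{AD}. Each of the two series depends only on one of the two checkerboard graphs of a reduced alternating diagram, with parallel edges identified. The series is multiplicative when two graphs are glued along an edge. For a polygon with $b\ge3$ sides it is a series
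\[
h_b=1-x+(-1)^b x^{b-1}+O(x^{b})
\]
in the usual variable $x$ of the Jones polynomial or in its inverse.

\begin{proof}[Proof of Corollary~\ref{Main Corollary}(b)]
These knots are the mirror images of the knots denoted by $K_n(\pm1)$ in~\cite{PY}, with $p=2n+1$. It is shown there that they are fibered and have the same Alexander polynomial. Write $[a_1,\dots,a_7]$ for $a_1+1/(a_2+1/(\cdots+1/a_7))$. The Euclidean algorithm gives
\begin{align*}
\frac{4p^3-p}{4p^2-1-2p}&=[\,p,\,1,\,1,\,p-2,\,1,\,1,\,p\,],\\
\frac{4p^3-p}{4p^2-1+2p}&=[\,p-1,\,1,\,1,\,p,\,1,\,1,\,p-1\,].
\end{align*}
Consider the alternating $4$-plat diagram of $[a_1,\dots,a_7]$ with $a_1,a_7\ge2$. Its two reduced checkerboard graphs are chains of polygons glued along edges. The numbers of sides are $a_1+1$, $a_3+2$, $a_5+2$, $a_7+1$ in one graph, and $a_2+2$, $a_4+2$, $a_6+2$ in the other. So the unordered pairs formed by the head and the tail of the two knots are
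\[
\{\,h_3^2h_{p+1}^2,\ h_3^2h_p\,\}\quad\text{and}\quad\{\,h_3^2h_p^2,\ h_3^2h_{p+2}\,\}.
\]
In each pair the first series begins with $1-4x$ and the second with $1-3x$. Since $h_p\ne h_{p+1}$, the two first series are different. Hence the colored Jones polynomials of the two knots differ, even after taking a mirror image, and Theorem~\ref{Main Theorem} applies.
\end{proof}

\begin{rem}
The case $p=3$ is the pair $b(105,64)$, $b(105,76)$ of~\cite{FS:99}, up to mirror images.
\end{rem}

\begin{rem}
A cusp neighborhood is obtained from $N$ by attaching one more $2$-handle, along the $S^1$ factor. This handle kills the fundamental group, and with it the covering used in Theorem~\ref{Thm:tori}. So our argument gives no information on diffeomorphisms of the closed manifolds $E(2)_K$ which do not preserve $N_K$.
\end{rem}

\end{document}
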